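\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\Ab}{\mathbf A}
\newcommand{\nb}{\mathbf n}
\newcommand{\hh}{\mathfrak h}
\newcommand{\bb}{\mathfrak b}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

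\title[Proximity and Josephson conditions]
{On the microscopic origin of the proximity and Josephson conditions
for superconductors surrounded by normal conductors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 82D55, Secondary 35Q56, 81Q20}
\keywords{BCS theory, Ginzburg-Landau theory, proximity effect,
Josephson effect, third critical field}

\begin{document}

\begin{abstract}
We study the BCS functional for two metals which meet along a smooth,
atomically sharp interface, at weak coupling and in an applied magnetic
field. Near the critical temperature we derive Ginzburg-Landau theory
together with its interface conditions, for every transparency of the
contact. A good contact gives the transmission conditions of the proximity
effect, the conductivity ratio being the ratio of the electron densities.
A tunnel barrier gives Josephson's relation with the Ambegaokar-Baratoff
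constant, or de Gennes' Robin condition if the outer metal has no pairing
interaction. We also prove that global and local stability of the BCS normal
state are decided by the limiting linear problem. In particular, the third
critical field of the generalized Ginzburg-Landau model is the limit of the
microscopic one.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

When a superconductor touches another metal, Cooper pairs cross the contact.
If the contact is good, superconductivity leaks into the second metal and is
weakened in the first. This is the proximity effect. If the two are separated
by a thin insulating layer, the pairs tunnel, and carry a current proportional
to the sine of the phase difference. This is the Josephson effect. In
Ginzburg-Landau theory both effects are put in by hand, as conditions on the
interface.

The transition to the normal phase depends on these conditions at leading
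order. For a cylinder of cross section $\Omega$ inside a normal conductor
$\tO\setminus\Omega$, the model of \cite{CDG,Gi} leads to the quadratic form
\begin{equation}\label{FKform}
\int_\Omega\big(|\nabla_{\kappa H\mathbf F}\psi|^2-\kappa^2|\psi|^2\big)
+\int_{\tO\setminus\Omega}\Big(\frac1m|\nabla_{\kappa H\mathbf F}\psi|^2
+a\kappa^2|\psi|^2\Big),\qquad\psi\in H^1(\tO),
\end{equation}
where $\nabla_\Ab=\nabla-i\Ab$ and $\operatorname{curl}\mathbf F=1$.
Kachmar \cite{Ka} showed that the nucleation field exceeds the bulk value, to
leading order in $\kappa$, exactly when $m>1$. Fournais and Kachmar \cite{FK}
proved that the transition is sharp for large $m$ and $\kappa$. It is natural
to ask whether \eqref{FKform} follows from the microscopic theory, for which
contacts it does, and what $m$ is.

Answers on a formal level were given by de Gennes \cite{dG} and Zaitsev
\cite{Za}, and for tunnel barriers by Josephson \cite{Jo} and
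Ambegaokar-Baratoff \cite{AB}. The rigorous derivation of Ginzburg-Landau
theory from BCS theory is due to Frank, Hainzl, Seiringer and Solovej
\cite{FHSS,FHSS2}; see also \cite{DHM,FHO}. These works treat one material in
slowly varying fields. For one material with a boundary, Frank, Lemm and Simon
\cite{FLS} treat the low density limit at zero temperature, and Hainzl, Roos
and Seiringer \cite{HRS,RS} study the linear criterion on a half-line or
half-space without magnetic field. We know of no earlier rigorous derivation of
the conditions at an interface between two metals. That is the purpose of this
paper.

Let $d\in\{2,3\}$, and let $\Omega,\tO\subset\R^d$ be smooth bounded domains
with $\overline\Omega\subset\tO$. We put $\Omega_+=\Omega$,
$\Omega_-=\tO\setminus\overline\Omega$ and $\Sigma=\partial\Omega$. In
microscopic units the sample is $\tO/h$, with $h$ small. The Fermi momentum
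$k$ equals a constant $k_\pm>0$ in $\Omega_\pm/h$, and the interface carries a
barrier of strength $Z\ge0$. Given a smooth vector field $\Ab$ on $\R^d$, we put
$\Ab_h(x)=h\Ab(hx)$ and define the one-body operator $\hh$ by
\[
\langle u,\hh u\rangle=\frac12\int_{\tO/h}\big(|\nabla_{\Ab_h}u|^2-k^2|u|^2\big)
+Z\int_{\Sigma/h}|u|^2,\qquad u\in H^1_0(\tO/h).
\]
A plane wave with tangential momentum $\xi'$, $|\xi'|<\min k_\pm$, has normal
momenta $p_\pm=(k_\pm^2-|\xi'|^2)^{1/2}$. Its transmission probability, and the
Landauer conductance of the contact per unit area, are
\[
\mathcal T(\xi')=\frac{4p_+p_-}{(p_++p_-)^2+4Z^2},\qquad
\sigma(Z)=\int_{|\xi'|<\min k_\pm}\mathcal T(\xi')\,\frac{d\xi'}{(2\pi)^{d-1}} .
\]
Notice that $\sigma(Z)$ is comparable to $(1+Z^2)^{-1}$.

The pair interaction $V\geq0$ is bounded, radial and supported in
$\{|x|\le r_0\}$. We assume that $\widehat V(\xi)=\int Ve^{-i\xi\cdot x}dx$ is
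positive for $|\xi|\le2\max k_\pm$. The coupling $g(x,y)$ equals $g_\pm$ if
$x,y\in\Omega_\pm/h$, and is zero otherwise. The BCS functional at temperature
$T$ is (see \cite{HHSS,FHSS})
\begin{equation}\label{BCS}
\cF(\Gamma)=\Tr\hh\gamma+T\Tr\Gamma\ln\Gamma
-\iint g(x,y)V(x-y)|\alpha(x,y)|^2dx\,dy .
\end{equation}
It is defined on states
$\Gamma=\left(\begin{smallmatrix}\gamma&\alpha\\ \overline\alpha&1-\overline\gamma\end{smallmatrix}\right)$
with $0\le\Gamma\le1$ and $\Tr(1+|\hh|)\gamma<\infty$. The normal state
$\Gamma_{\rm n}$ has $\alpha=0$ and $\gamma=(1+e^{\hh/T})^{-1}$.

Let $v=\sqrt V$ and $\hh_\pm=\frac12(-\nabla^2-k_\pm^2)$ on $L^2(\R^d)$, and let
$\Lambda_\pm(T)$ be the norm of $v\,\hh_\pm^{-1}\tanh(\hh_\pm/2T)\,v$. The bulk
critical temperatures of the two metals are determined by
$g_\pm\Lambda_\pm(T_c^\pm)=1$, see \cite{HHSS}. We fix $\eta>0$ and work in the
regime
\begin{equation}\label{regime}
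t=h^{-\eta},\qquad T=ht,\qquad \ln\frac T{T_c^\pm}=\frac{U_\pm}{t^2},\qquad
\lim_{h\to0}\frac{t\,\sigma(Z)}8=J\in[0,\infty].
\end{equation}
Thus the coupling is of order $1/|\ln h|$, the sample measures $t$ coherence
lengths $1/T$, and $Z$ may depend on $h$. The $U_\pm$ are real constants. We
also allow $U_-=+\infty$, which means $g_-=0$.

Let $N_\pm=(2\pi)^{-d}|\mathbb S^{d-1}|k_\pm^{d-2}$ be the densities of states,
$c_0=7\zeta(3)/(8\pi^2)$ and $D_\pm=c_0N_\pm k_\pm^2/d$. The limiting functional
is $\cE=\mathcal Q+\mathcal R$, where
\begin{equation}\label{GL}
\begin{split}
\mathcal Q(\psi)&=\sum_\pm\int_{\Omega_\pm}\big(D_\pm|\nabla_{2\Ab}\psi|^2
+2N_\pm U_\pm|\psi|^2\big)+J\int_\Sigma|\psi_+-\psi_-|^2,\\
\mathcal R(\psi)&=c_0\sum_\pm N_\pm\int_{\Omega_\pm}|\psi|^4 .
\end{split}
\end{equation}
Here $\psi=(\psi_+,\psi_-)\in H^1(\Omega_+)\oplus H^1(\Omega_-)$. An infinite
coefficient is read as a constraint: $\psi\in H^1(\tO)$ if $J=\infty$, and
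$\psi_-=0$ if $U_-=\infty$. Finally, $j_\pm(x)$ denotes the mean of
$e^{i\xi\cdot x}$ over $|\xi|=k_\pm$.

Our main result is the following.

\begin{thm}\label{thm-main}
There exists $\eta_0>0$ such that the following holds for $0<\eta<\eta_0$. In
the regime \eqref{regime}, as $h\to0$,
\[
\inf\cF-\cF(\Gamma_{\rm n})=\frac{h^{2-d}}{4t^2}\big(\min\cE+o(1)\big).
\]
If $\cF(\Gamma_h)\le\inf\cF+o(h^{2-d}t^{-2})$, then every sequence $h\to0$ has a
subsequence along which, for some minimizer $\psi$ of $\cE$,
\[
\sum_\pm\int_{\Omega_\pm/h}\int_{\R^d}\Big|2gV(x-y)\alpha_h(x,y)
-h\psi(hy)\frac{(Vj_\pm)(x-y)}{\int Vj_\pm^2}\Big|^2dx\,dy=o(h^{2-d}).
\]
\end{thm}

\begin{rem}
With $\nb$ the outward normal of $\Omega$, minimizers of $\cE$ satisfy
\begin{equation}\label{interface}
D_+\,\nb\cdot\nabla_{2\Ab}\psi_+=D_-\,\nb\cdot\nabla_{2\Ab}\psi_-
=J(\psi_--\psi_+)\quad\text{on }\Sigma
\end{equation}
when $J$ and $U_-$ are finite. We single out three cases.
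\begin{enumerate}
\item If $Z^2\ll t$, for instance if $Z$ is fixed, then $J=\infty$. The order
parameter is continuous, and the first equality in \eqref{interface} is the
transmission condition of \cite{CDG,FK} with
\[
m=D_+/D_-=(k_+/k_-)^d .
\]
So $m$ is the ratio of the electron densities, and it does not depend on $Z$.
\item If $Z^2$ is of order $t$, the current through $\Sigma$ is proportional to
$J|\psi_+\psi_-|$ times the sine of the phase difference. Restoring the factor
$2$ for spin, and writing $\Delta_\pm=h\psi_\pm$, the interface energy is
$\sigma|\Delta_+-\Delta_-|^2/(16T)$ per unit area. With $1/R_N=e^2\sigma/\pi$ the
critical current density is $\pi|\Delta_+\Delta_-|/(4eR_NT)$, which is the formula
of \cite{AB} near $T_c$.
\item If $g_-=0$, we get de Gennes' condition
$D_+\,\nb\cdot\nabla_{2\Ab}\psi+J\psi=0$, with extrapolation length $D_+/J$.
\end{enumerate}
\end{rem}

An energy asymptotics cannot tell whether the minimizer is exactly normal. The
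next theorem does. Let $\mu$ be the infimum of $\mathcal Q(\psi)/\|\psi\|^2$.

\begin{thm}\label{thm-sharp}
Under the hypotheses of Theorem~\ref{thm-main}, the following holds for small $h$.
\begin{enumerate}
\item If $\mu>0$, then $\Gamma_{\rm n}$ is the unique global minimizer of $\cF$.
\item If $\mu<0$, then $\Gamma_{\rm n}$ is not a local minimizer of $\cF$ in the
operator norm.
\end{enumerate}
\end{thm}

Take $d=2$, $Z$ fixed, and
\begin{equation}\label{dictionary}
k_+^2=mk_-^2,\quad 2\Ab=\kappa H\mathbf F,\quad
U_+=-\tfrac14c_0k_+^2\kappa^2,\quad U_-=\tfrac14a\,c_0k_+^2\kappa^2 .
\end{equation}
Then $\mathcal Q/D_+$ is the form \eqref{FKform}. Let $\Omega$ and $\tO$ be simply
connected and $a>0$. By \cite[Theorems~1.5 and 3.5]{FK}, if $m$ is large and then
$\kappa$ is large, there is a number $H_{C_3}(a,m;\kappa)$ such that the lowest
eigenvalue of \eqref{FKform} is negative for $0<H<H_{C_3}$ and positive for
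$H>H_{C_3}$. Theorem~\ref{thm-sharp} therefore gives:

\begin{corol}
Fix such $a,m,\kappa$, fix $H>0$, and assume \eqref{dictionary}. For small $h$, the
BCS normal state is unstable if $H<H_{C_3}(a,m;\kappa)$, and it is the unique
global minimizer if $H>H_{C_3}(a,m;\kappa)$.
\end{corol}

\begin{rem}
As in \cite{FHSS}, the magnetic potential is prescribed, so we do not derive the
field energy. The functional $\cE$ has a quartic term in the outer metal which
the model of \cite{FK} omits. Neither difference affects \eqref{FKform}. We have
not tried to optimize $\eta_0$.
\end{rem}

The difficulty is one of precision. The two competing terms in the BCS energy
are of relative size $|\ln h|$, and $\cE$ appears at order $t^{-2}$. The interface
is not a small perturbation, and it acts on every scale between the Fermi
wavelength and the coherence length. Following the idea behind Anderson's theorem
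\cite{An} and de Gennes' sum rule \cite{dG}, we split the quadratic part of the
energy into a density of states and a non-negative Dirichlet form. The first key
point is that the interface hardly changes the averaged density of states, even
for grazing electrons (Lemma~\ref{lem-dos}). The second is that the Dirichlet form
can be evaluated along classical rays which split at $\Sigma$
(Lemma~\ref{lem-rays}).

Section~\ref{sec-prel} reduces the problem to a functional of the pair field and
collects one-body estimates. Sections~\ref{sec-dos} and \ref{sec-dir} treat the
density of states and the Dirichlet form. The theorems are proved in
Section~\ref{sec-proof}. The appendix contains the geometric optics construction.

\section{Preliminaries}\label{sec-prel}

Constants in $\lesssim$ and $O(\cdot)$ do not depend on $h$, $Z$ or the frequency
$\omega$. We write $O(h^\eps)$, and say \emph{negligible}, when $\eps>0$ can be
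chosen independently of $\eta$ for small $\eta$. Fixed powers of $t$ and $|\ln h|$
can thus be absorbed in $O(h^\eps)$. This happens finitely many times and
determines $\eta_0$. For operators, $\|\cdot\|_p$ is the Schatten norm. We put
$\cS=(\Sigma\cup\partial\tO)/h$ and $\delta(x)=\dist(x,\cS)$. Sums over $\omega$ run
over $\pi T,3\pi T,5\pi T,\dots$, and $\nu=\omega/h$.

\subsection{The bulk problem}
The facts below are standard, cf.\ \cite{FHNS}. On $L^2(\{|x|\le r_0\})$ let
\[
B^\pm_\omega=v(\hh_\pm^2+\omega^2)^{-1}v,\qquad
K_\pm=4T\sum_\omega B_\omega^\pm=v\,\hh_\pm^{-1}\tanh(\hh_\pm/2T)\,v .
\]
Define $B^\pm$ by letting $\langle\varphi,B^\pm\varphi\rangle$ be $N_\pm$ times the
mean of $|\widehat{v\varphi}|^2$ over $|\xi|=k_\pm$. The spectral density of
$\hh_\pm$, multiplied by $v$ on both sides, is smooth near energy $0$ and equals
$B^\pm$ there. Hence, in norm,
\begin{equation}\label{bulk}
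\omega B^\pm_\omega=\pi B^\pm+O(\omega^{1/2}),\quad
K_\pm=2|\ln T|B^\pm+O(1),\quad -T\partial_TK_\pm=2B^\pm+o(1).
\end{equation}
The non-zero spectrum of $B^\pm$ is that of an operator on the sphere with kernel
proportional to $\widehat V(\xi-\xi')>0$. Its top eigenvalue $N_\pm\int Vj_\pm^2$ is
therefore simple, with eigenvector $vj_\pm$. So $\Lambda_\pm(T)$ is a simple
eigenvalue of $K_\pm$ with a gap $\gtrsim|\ln h|$, and it has a real radial
eigenvector $\varphi_\pm$. We normalize it by $\widehat{v\varphi_\pm}=1$ on
$|\xi|=k_\pm$. Then
\begin{equation}\label{phi}
\varphi_\pm\to\frac{vj_\pm}{\int Vj_\pm^2},\qquad
\big(g_\pm^{-1}-\Lambda_\pm(T)\big)\|\varphi_\pm\|^2=\frac{2N_\pm U_\pm+o(1)}{t^2}.
\end{equation}

\subsection{Reduction to the pair field}
A \emph{pair field} is a square integrable function $\Phi(x,y)$ on
$\{y\in\tO/h,\ |x-y|\le r_0\}$. We write $\Phi_y=\Phi(y+\cdot,y)$, and the sign $\pm$
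always refers to the metal containing $y$. By $\Delta=v\Phi$ we mean the operator on
$L^2(\tO/h)$ with kernel $v(x-y)\Phi(x,y)$. We call $\Phi$ \emph{admissible} if it is
symmetric and supported in $\{g>0\}$. Let $\Phi^\perp_y$ be the component of $\Phi_y$
orthogonal to $\varphi_\pm$. For $\psi\in L^2(\tO)$ we put
\[
(I\psi)_y=h\psi(hy)\varphi_\pm,\qquad
\psi^h=\text{multiplication by }h\psi(h\,\cdot).
\]

Let $G=(\hh-i\omega)^{-1}$ and $G'=(\overline\hh-i\omega)^{-1}$, with polar
decompositions $G=\Theta|G|$ and $G'=\Theta'|G'|$. For an operator $\Delta$ we set
\[
S=|G|^{1/2}\Delta|G'|^{1/2},\quad X=\Theta S\Theta'^*S^*,\quad
q_\omega(\Delta)=\|S\|_2^2,\quad W_\omega(\Delta)=\ln|\det(1+X)| .
\]
For admissible $\Phi$ define
\[
\cG(\Phi)=\|g^{-1/2}\Phi\|^2-4T\sum_\omega W_\omega(v\Phi).
\]

\begin{lem}\label{lem-red}
We have $4(\inf\cF-\cF(\Gamma_{\rm n}))=\inf\cG$, and
$4(\cF(\Gamma)-\cF(\Gamma_{\rm n}))\ge\cG(2gv\alpha)$ for every state. If
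$\cG(\Phi)<0$, there is a state with $\cF(\Gamma)<\cF(\Gamma_{\rm n})$ and
$\|\Gamma-\Gamma_{\rm n}\|\le C(h)\|\Phi\|$.
\end{lem}

\begin{proof}
We write $-gV|\alpha|^2=\min_\Phi\big(|\Phi|^2/(4g)-\Re\,\overline\Phi v\alpha\big)$,
the minimum being attained at $\Phi=2gv\alpha$. It remains to show that
\[
\inf_\Gamma\big(\Tr\hh\gamma+T\Tr\Gamma\ln\Gamma-\Re\langle\Delta,\alpha\rangle\big)
-\cF(\Gamma_{\rm n})=-T\sum_\omega W_\omega(\Delta).
\]
Compress to the first $n$ eigenfunctions of $\hh$. The minimizer is then the Gibbs
state $(1+e^{\mathcal H_\Delta/T})^{-1}$ of
$\mathcal H_\Delta=\left(\begin{smallmatrix}\hh&-\Delta\\-\Delta^*&-\overline\hh\end{smallmatrix}\right)$,
and the left side is
$-\frac T2\Tr[\ln\cosh(\mathcal H_\Delta/2T)-\ln\cosh(\mathcal H_0/2T)]$. The formula
follows from $\cosh(E/2T)=\prod_\omega(1+E^2/\omega^2)$ and
$\det(\mathcal H_\Delta-i\omega)=\det(\mathcal H_0-i\omega)\det(1+X)$.

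Now let $n\to\infty$. The right side converges since
$\|X\|_1\le\omega^{-2}\|\Delta\|_2^2$. For the upper bound we extend the Gibbs state by
the normal state, which also proves the last assertion. For the lower bound we use
that removing the off-diagonal blocks of the compression increases the entropy.
\end{proof}

Let $\bb_\omega(\Phi)=\int\langle\Phi_y,B^\pm_\omega\Phi_y\rangle dy$. Then
\begin{equation}\label{split}
\cG(\Phi)=\mathcal U(\Phi)+\mathcal K(\Phi)
+4T\sum_\omega\big(\bb_\omega(\Phi)-W_\omega(v\Phi)\big),
\end{equation}
where
\begin{align*}
\mathcal U(\Phi)&=\int(g_\pm^{-1}-\Lambda_\pm(T))\|\Phi_y\|^2dy=O(t^{-2})\|\Phi\|^2,\\
\mathcal K(\Phi)&=\int\langle\Phi_y,(\Lambda_\pm(T)-K_\pm)\Phi_y\rangle dy
\gtrsim|\ln h|\,\|\Phi^\perp\|^2 .
\end{align*}
We introduce the two Dirichlet forms
\[
\cD_\omega(\Delta)=\tfrac12\|G\Delta-\Delta G'\|_2^2,\qquad
\cD'_\omega(\Delta)=\tfrac12\big\||G|\Delta-\Delta|G'|\big\|_2^2 .
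\]
Expanding the squares gives the sum rule
\begin{equation}\label{sumrule}
\Re\Tr X+\cD_\omega(\Delta)=q_\omega(\Delta)+\cD'_\omega(\Delta)
=\tfrac12\|G\Delta\|_2^2+\tfrac12\|\Delta G'\|_2^2 .
\end{equation}

\begin{lem}\label{lem-det}
Let $s_j$ be the singular values of $S$. Then
\begin{equation}\label{weyl}
q_\omega-W_\omega\ge\sum_j\big(s_j^2-\ln(1+s_j^2)\big)\ge0 .
\end{equation}
If $S=S_0+S_1$ with $\|S_0\|\le\frac12$, and $X_0$ corresponds to $S_0$, then
\begin{equation}\label{expand}
W_\omega-\Re\Tr X+\tfrac12\Re\Tr X_0^2
\le C\big(\|S_0\|^2\|S_0\|_4^4+\|S_0\|_4^2\|S_1\|_2+\|S_1\|_2^2\big).
\end{equation}
If $S_1=0$, this holds for the absolute value of the left side.
\end{lem}

\begin{proof}
The inequalities of Weyl and Horn \cite{Si} give $|\det(1+X)|\le\prod(1+s_j^2)$, which
is \eqref{weyl}. Let
$Y=\left(\begin{smallmatrix}0&\Theta S\\-\Theta'^*S^*&0\end{smallmatrix}\right)=Y_0+Y_1$.
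Then $\det(1+X)=\det_2(1+Y)$ and $\Tr X=-\frac12\Tr Y^2$. With $Y_2=(1+Y_0)^{-1}Y_1$,
\[
{\det}_2(1+Y)={\det}_2(1+Y_0)\,{\det}_2(1+Y_2)\,e^{-\Tr Y_0Y_2}.
\]
We expand $\ln\det(1+X_0)$ in powers of $X_0$, and use
$|\det_2(1+Y_2)|\le e^{\|Y_2\|_2^2/2}$ and $Y_0Y_2=Y_0Y_1-Y_0^2Y_2$.
\end{proof}

\subsection{Basic estimates on the one-body operator}
Functions in the domain of $\hh$ are $H^2$ on each side of $\Sigma/h$, and
$\partial_\nb u_--\partial_\nb u_+=2Zu$. All $H^2$ norms below are taken on the two sides
separately. The local $H^2$ estimates are uniform in $h$ and $Z$. Indeed, they are
proved by tangential difference quotients, and the barrier enters with a favorable
sign. For $u$ in the domain put
\[
\cA(u)=(\|\hh u\|+h\|u\|)(\|\hh u\|+\|u\|).
\]
The next lemma is an estimate of Agmon-H\"ormander type \cite{AH}. We prove it with
Morawetz multipliers, as in \cite{PV}.

\begin{lem}\label{lem-mor}
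For every ball $B_R$ of radius $R\ge1$,
\begin{equation}\label{mor1}
\|u\|^2_{H^2(B_R)}\lesssim R\,\cA(u).
\end{equation}
There are $c,Z_0>0$ such that
\begin{align}
\int_{\delta<R}|\nabla\delta\cdot\nabla u|^2&\lesssim R\,\cA(u)+R^{-2}\|u\|^2
&&\text{for }1\le R\le c/h,\label{mor2}\\
\int_{\Sigma/h}\big(|\partial_\nb u_\pm|^2+Z^2|u|^2\big)&\lesssim\cA(u)
&&\text{for }Z\ge Z_0.\label{mor3}
\end{align}
\end{lem}

\begin{proof}
Since $\Ab_h=O(h)$, we may assume $\Ab=0$. Let $Y$ be a smooth vector field tangent to
$\cS$. Its flow preserves $k$. Differentiating the form of $\hh$ along the flow gives
\begin{multline}\label{mult}
2\Re\big\langle\hh u,(Y\cdot\nabla+\tfrac12\Div Y)u\big\rangle
=\Re\int\overline{\nabla u}\cdot DY\,\nabla u\\
+Z\int_{\Sigma/h}(\nb\cdot DY\,\nb)|u|^2-\frac14\int(\nabla^2\Div Y)|u|^2 .
\end{multline}
If $Y$ and $\Div Y$ are bounded, the left side is $O(\cA(u))$. So is the effect of errors
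$O(h)$ in $DY$ and $\nabla^2\Div Y$. Taking $Y=\tanh(\delta/R)\nabla\delta$, cut off at
a distance of order $1/h$ from $\cS$, we get \eqref{mor2}.

The bound \eqref{mor1} is trivial for $R\ge c/h$. Fix the center $y$, and let
\[
n(R)=\sup_{R'\ge R}\frac1{R'}\int_{B_{R'}}|u|^2 .
\]
Suppose first that $y\in\cS$. In boundary normal coordinates $z$ centered at $y$, take
$Y=z(R^2+|z|^2)^{-1/2}$, cut off at $|z|\sim1/h$. The metric is Euclidean up to
$O(h|z|)$. So, up to $O(h)$, the matrix $DY$ is non-negative, it is $\gtrsim1/R$ on
$B_{2R}$, and $|\nabla^2\Div Y|\lesssim(R+|z|)^{-3}$. Thus
\[
\frac1R\int_{B_{2R}}|\nabla u|^2+\frac ZR\int_{B_{2R}\cap\Sigma/h}|u|^2
\lesssim\cA(u)+R^{-2}n(R).
\]
Testing $\hh u$ against $u$ times the square of a cut-off, and using $k\ge\min k_\pm$, we
get the same bound for $R^{-1}\int_{B_R}|u|^2$. Hence $n(R_0)\lesssim\cA(u)$ for a large
fixed $R_0$, and \eqref{mor1} follows by elliptic regularity. This also covers all balls
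with $R\gtrsim\delta(y)$. For the remaining balls we repeat the argument with $z=x-y$ and
the cut-off at $|z|\sim\delta(y)/2$. The cut-off error is
$\lesssim\delta(y)^{-1}\|u\|^2_{H^1(B_{\delta(y)})}\lesssim\cA(u)$.

For \eqref{mor3} we work in a collar of $\Sigma/h$ of width $c/h$, with a cut-off $\zeta$ in
the normal variable. Let $F$ be a smooth, compactly supported function of the Laplacian of
$\Sigma/h$, equal to $1$ on a large fixed interval, and let it act in the tangential
variables. Then $u_1=\zeta Fu$ and $u_2=\zeta(1-F)u$ lie in the domain. As $F$ is a
semiclassical pseudodifferential operator on $\Sigma$, we have
$\|\hh u_i\|\lesssim\|\hh u\|+h\|u\|$.

The function $u_2$ has large tangential frequency, so
$\langle u_2,\hh u_2\rangle\ge\|u_2\|^2$ and therefore $\|u_2\|_{H^2}^2\lesssim\cA(u)$. For
$u_1$, Rellich's identity with the normal field, on each side separately, gives
\[
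\sum_\pm\|\partial_\nb u_{1,\pm}\|^2_{L^2(\Sigma/h)}\lesssim\cA(u)+\|u_1\|^2_{H^1(\Sigma/h)}
\lesssim\cA(u)+\|u_1\|^2_{L^2(\Sigma/h)} .
\]
By the jump condition the last term can be absorbed when $Z$ is large. The jump condition
also gives the bound on $Z^2|u|^2$.
\end{proof}

Let $\Pi_\omega$ be the spectral projection of $\hh$ on $[-\omega,\omega]$. For
$h\le\omega\le1$, \eqref{mor1} and the embedding $H^2\subset L^\infty$ give
\begin{equation}\label{cluster}
\|G1_{B_R}\|^2\lesssim\frac R\omega,\qquad
\|\Pi_\omega u\|^2_{H^2(B_R)}\lesssim R\omega\|u\|^2,\qquad
\Tr\Pi_\omega\lesssim\omega h^{-d}.
\end{equation}
Estimating kernels column by column, we get
\begin{equation}\label{HS}
\|Gv\Phi\|_2^2+\|v\Phi G'\|_2^2\lesssim\frac{\|\Phi\|^2}{\omega+\omega^2},\qquad
\|G\psi^h\|_2^2+\|\psi^hG'\|_2^2\lesssim\frac{h^{2-d}\|\psi\|^2}{\omega}.
\end{equation}
The first bound holds for all $\omega\geq h$. By the Cauchy-Schwarz inequality,
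\[
\|(1-\Pi_{\omega'})S\|_2^2\le\|(1-\Pi_{\omega'})G\Delta\|_2\|\Delta G'\|_2,
\]
and similarly on the right. So \eqref{HS} yields, for $\omega\le\omega'\le1$,
\begin{equation}\label{window}
q_\omega(v\Phi)\le\|\Pi_{\omega'}S\,\overline{\Pi_{\omega'}}\|_2^2
+C(\omega\omega')^{-1/2}\|\Phi\|^2 .
\end{equation}

Away from $\cS$ we may use the free resolvent $G_0=(\hh_\pm-i\omega)^{-1}$. Let
$\Delta=v\Phi$ be supported in one metal, at a distance $\ge L$ from $\cS$, where
$1\ll L\lesssim1/h$. If $f$ is a column of $\Delta$, then
$\|G_0f\|_{H^1}\lesssim\omega^{-1/2}\|f\|$. We cut $G_0f$ off at distance $L/2$ and apply
$\hh-i\omega$. This gives the first of the bounds
\begin{equation}\label{free}
\begin{split}
\|(G-G_0)\Delta\|_2+\|\Delta(G'-G_0)\|_2&\lesssim L^{-1}\omega^{-3/2}\|\Phi\|,\\
\|[G_0,\Delta]\|_2&\lesssim\omega^{-3/2}\|(\nabla_x+\nabla_y)\Phi\| .
\end{split}
\end{equation}
The second follows from $\nabla_x^2-\nabla_y^2=(\nabla_x-\nabla_y)\cdot(\nabla_x+\nabla_y)$.

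Finally, $vI\psi$ may be replaced by a multiplication operator. Since
$\widehat{v\varphi_\pm}-1$ vanishes on $|\xi|=k_\pm$, the Paley-Wiener theorem shows that
$v\varphi_\pm$ minus the Dirac mass equals $\hh_\pm u$, with $u$ compactly supported and
bounded in $L^2$. So $G$ maps each translate of this difference, away from $\cS$, to a
function of norm $O(1)$ when $h\le\omega\le1$. Suppose that $\psi(h\cdot)$ vanishes on
$\{\delta\le2r_0\}$, and that $\|\psi(\cdot+hr)-\psi\|=O(h^\eps)\|\psi\|$ for $|r|\le r_0$. Then
$I\psi$ is symmetric up to a negligible error, and for $\omega\le h^{1/2}$,
\begin{equation}\label{local}
\|G(vI\psi-\psi^h)\|_2^2+\|(vI\psi-\psi^h)G'\|_2^2=O(h^\eps)\,\frac{h^{2-d}\|\psi\|^2}\omega .
\end{equation}

\begin{lem}\label{lem-quartic}
Let $\omega/T$ be fixed and $\psi_h\to u$ in $L^4(\tO)$. For $\Delta=(\psi_h)^h$ we have
$\|S\|_4^4\lesssim h^{1-d}\nu^{-3}$ and
\[
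h^{d-1}\nu^3\Tr X^2\to\frac\pi2\sum_\pm N_\pm\int_{\Omega_\pm}|u|^4 .
\]
\end{lem}

\begin{proof}
Interpolation between \eqref{HS} and $\|S\|\le\|\psi\|_\infty/\nu$ gives
$\|S\|_4^4\lesssim h^{1-d}\nu^{-3}\|\psi\|_{L^4}^4$. So we may assume
$\psi_h=u\in C_0^\infty(\Omega_+\cup\Omega_-)$, and by \eqref{local} we may pass between $u^h$
and $vIu$. By \eqref{free} with $L\sim1/h$, replacing all resolvents by free ones and commuting
them with $\Delta$ has relative cost $O(1/\nu)$. Here two factors of $\Delta$ are estimated in
the Hilbert-Schmidt norm and two in the operator norm. What remains is $h^{4-d}\int|u|^4$ times
$(2\pi)^{-d}\int(\hh_\pm(\xi)^2+\omega^2)^{-2}d\xi=(1+o(1))\pi N_\pm/(2\omega^3)$.
\end{proof}

\section{The density of states near the interface}\label{sec-dos}

Fix $b=10^{-3}$. A second constant $b'\in(0,\frac14)$, independent of $\eta$, will be chosen in
Proposition~\ref{prop-apriori}. For $\pi T\le\omega\le h^{b'}$ we put
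\[
\omega_*=ht^9,\qquad\bar\omega=\max(\omega,\omega_*),\qquad
\ell_1\approx\bar\omega^{-1+b},\qquad\ell=\bar\omega^{-1+2b},\qquad\rho=t^{1/50}/\omega,
\]
where $\ell_1$ is rounded up to a power of $2$. Let $P_\omega$ replace $y\mapsto\Phi_y$ by its mean
on each dyadic cube of side $\ell_1$ at distance $\ge\ell_1$ from $\cS$, and by $0$ elsewhere. This
is an orthogonal projection which commutes with $B_\omega^\pm$ and with $\Phi\mapsto\Phi^\perp$. For
$\omega\le\omega_*$ it does not depend on $\omega$, and we call it $P$.

\subsection{An averaging lemma}
The interior part of the next proof is a form of velocity averaging \cite{GLPS}.

\begin{lem}\label{lem-av}
For $\omega\le h^{b'}$ we have $\omega\,q_\omega(v(1-P_\omega)\Phi)=O(h^\eps)\|\Phi\|^2$.
\end{lem}

\begin{proof}
For $\omega\le\omega_*$ we have $q_\omega\le t^{16}q_{\omega_*}$, so we may assume
$\omega\ge\omega_*$. Put
\[
\omega'=\omega^{1-b/32},\qquad R=\omega^{-b/8},\qquad L=\omega^{-1+b/2}.
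\]
By \eqref{window} and duality, it suffices to prove
\begin{equation}\label{dual}
\|(1-P_\omega)v\alpha\|^2\lesssim R^{-1/2}\omega'
\end{equation}
for every normalized $\alpha(x,y)$ which lies in the range of $\Pi_{\omega'}$ in each variable. We
apply \eqref{cluster} in one variable and integrate in the other. This shows that the squared $L^2$
norms on $\{|x-y|\le CR\}$ of $\alpha$, of $\hh_x\alpha/\omega'$ and $\hh_y\alpha/\omega'$, and of the
first and second derivatives of $\alpha$ in either variable, are $O(R\omega')$. On
$\{|x-y|\le r_0\}$ the bound is $O(\omega')$.

\emph{The layer $\delta(y)\le2L$.} Fix such a $y$. Let $u=\alpha(\cdot,y)$ and
\[
n_y=\|u\|^2_{H^2(B_{CR}(y))}+\|\hh u/\omega'\|^2_{L^2(B_{CR}(y))}.
\]
We use normal coordinates $(x',x_d)$ for $\cS$ in which the metric at $y$ is Euclidean. Let $f(x')$
be a smooth average of $u(x',\cdot)$ over an interval of length $R$ which lies in one metal, within
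$3R$ of $y_d$. On $|x'-y'|\le R$,
\[
\|f\|_{H^1}^2\lesssim R^{-1}n_y,\qquad\|(\nabla'^2+k^2)f\|^2\lesssim R^{-3}n_y .
\]
Since $\int_{\R^{d-1}}(1+R\,||\xi'|^2-k^2|)^{-2}d\xi'\lesssim1/R$, a cut-off and Fourier inversion give
$|f|^2\lesssim R^{-2}n_y$ on $|x'-y'|\le R/2$. The function $u$, extended by zero, is in $H^1$. Hence
\[
\int_{|x-y|\le r_0}|u|^2\lesssim R^{-2}n_y+R\int_{B_{CR}(y)}|\partial_du|^2 .
\]
We integrate over $y$. In the last term we use \eqref{cluster} in $y$, and then \eqref{mor2} in $x$.
The layer contributes at most
$C\omega'\big(R^{-1}+R^2(L\omega'+L^{-2})\big)\lesssim\omega'/R$ to $\|v\alpha\|^2$.

\emph{The interior.} Let $F=w\alpha$. Here $w$ is the product of a cut-off to $|x-y|\lesssim R$ and a
cut-off to one metal which vanishes for $\delta(y)\le L$ and equals $1$ for $\delta(y)\ge2L$. With
$\nabla^\pm=\nabla_x\pm\nabla_y$,
\[
\nabla^+\cdot\nabla^-F=\nabla^+\cdot(\alpha\nabla^-w)+\nabla^+w\cdot\nabla^-\alpha
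+w(\nabla_x^2-\nabla_y^2)\alpha .
\]
Since $h\le\omega'\le1/L$, we obtain
\[
(\nabla_x^2+k^2)F=R^{-1}F_1,\qquad(\nabla_x^2-\nabla_y^2)F=L^{-1}F_2+R^{-1}\nabla^+\cdot F_3,
\]
with $\|F\|^2+\sum\|F_i\|^2\lesssim R\omega'$. Let $(p,\xi)$ be dual to $(y,x-y)$. On $|p|\ge R/L$ it
follows that $\|\Xi\widehat F\|^2\lesssim R\omega'$, where
\[
\Xi=1+R\big||\xi|^2-k^2\big|+R\,\big|2\xi\cdot p/|p|-|p|\big| .
\]
For $s\lesssim R$ the set $\{\xi:\Xi\le s\}$ has measure $O((s/R)^{3/2})$, uniformly in $p$. So
$\int\Xi^{-2}d\xi\lesssim R^{-3/2}$. By the Cauchy-Schwarz inequality in $\xi$, the part of $F$ with
$|p|\ge R/L$ has squared norm $O(R^{-1/2}\omega')$ on $\{|x-y|\le r_0\}$. By Poincar\'e's inequality,
the other part differs there from its cube means by $O((\ell_1R/L)^2\omega')$ in squared norm. As $F$
vanishes on the cubes which $P_\omega$ discards, \eqref{dual} follows.
\end{proof}

\subsection{Wave packets do not return}
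Fix a real $\chi\in C_0^\infty(B_1)$ with $\|\chi\|=1$. Let $\chi_y=\ell^{-d/2}\chi((\cdot-y)/\ell)$ and
$f=f_{y,\xi}=\chi_ye^{i\xi\cdot x}$. For every operator $K$,
\begin{equation}\label{frame}
\|K\|_2^2=\int\|K\chi_y\|_2^2\,dy=(2\pi)^{-d}\iint\|Kf_{y,\xi}\|^2dy\,d\xi .
\end{equation}
We write $\xi=(1+E/k^2)\xi_0$ with $|\xi_0|=k=k(y)$, and put $E_*=\bar\omega^{-b/2}/\ell$.

If $\delta(y)\ge\ell_1/2$, then $(\hh-\hh_\pm(\xi))f$ is $(1+|\xi|)/\ell$ times a packet of the same kind.
Using this twice, together with \eqref{cluster}, we get
\begin{equation}\label{packet}
\omega\|Gf\|^2\lesssim\frac{\ell}{(1+\ell|E|)^2}\quad(|\xi|\le2k),\qquad
\|Gf\|\lesssim|\xi|^{-2}\quad(|\xi|\ge2k).
\end{equation}
In particular, the region $|E|>E_*$ contributes negligibly to $\omega\int\|Gf\|^2d\xi$.

\begin{lem}\label{lem-dos}
If $\omega\le h^{b'}$ and $\Phi=P_\omega\Phi$, then
$\omega\|Gv\Phi\|_2^2=\omega\,\bb_\omega(\Phi)+O(h^\eps)\|\Phi\|^2$.
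\end{lem}

Grazing packets are reflected many times, and they are too numerous to be neglected at the precision
$t^{-2}$. As in Ivrii's work \cite{Iv}, we only use that they keep moving along the surface. We prove
this by a minimal velocity estimate, cf.\ \cite{HSS}.

\begin{proof}
Let $w_y=v\Phi_y$. In \eqref{frame} we replace the kernel $w_{y'}(x-y')\chi_y(y')$ of $v\Phi\chi_y$ by
$\chi_y(x)w_y(x-y')$. The squared $L^2$ error, integrated in $y$, is $O(\ell/\ell_1)\|\Phi\|^2$. By
\eqref{HS} we are left with
\[
(2\pi)^{-d}\iint|\widehat{w_y}(\xi)|^2\,\omega\|Gf_{y,\xi}\|^2dy\,d\xi .
\]
We claim that, for $\delta(y)\ge\ell_1$ and $|E|\le E_*$,
\begin{equation}\label{claim}
\omega\|Gf\|^2=\Re\int_0^\infty e^{-iEs}\langle\chi_y,\chi_y(\cdot-s\xi_0)\rangle\,ds+O(\omega\ell^2).
\end{equation}
The main term is $\ell$ times a Schwartz function of $\ell E$, with integral $\pi$ over $E\in\R$, and
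$E_*\omega\ell^2$ is negligible. So the lemma follows from \eqref{claim}, \eqref{packet} and \eqref{bulk}.

Let $u_s=e^{-is\hh}f$. Then $\omega\|Gf\|^2=\Re\int_0^\infty e^{-\omega s}\langle f,u_s\rangle ds$, and the
times $s\ge\rho$ contribute $O(h^\infty)$. As long as the segment from $y$ to $y+s\xi$ stays at distance
$>\ell$ from $\cS$, Duhamel's formula gives
\begin{equation}\label{flight}
u_s=e^{i\xi\cdot x-is\hh_\pm(\xi)}\exp\Big(i\int_{x-s\xi}^x\Ab_h\Big)\chi_y(x-s\xi)+O(|s|\ell^{-2}).
\end{equation}
For any large fixed $C_1$, the times $s\le C_1\ell$ thus give the right side of \eqref{claim}. It remains
to bound $|\langle f,u_s\rangle|=|\langle f,u_{-s}\rangle|$ for $C_1\ell\le s\le\rho$.

Suppose that $\delta(y)\ge c/h$, or that $|\xi_0\cdot\nabla\delta(y)|\ge k/2$. Since $h\rho\to0$,
\eqref{flight} holds up to time $\rho$ in at least one time direction. The contribution is
$O(\rho^2\ell^{-2})=O(\omega\ell^2)$.

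In the remaining case, let $\phi(x)$ be the scalar product of $\xi_0$ with the nearest point of $\cS$, cut
off at a distance of order $1/h$. Then $\nabla\phi$ is a smooth function of $hx$, it is tangent to $\cS$, and
$z:=\xi\cdot\nabla\phi(y)\gtrsim1$. Let $Q=-i(\nabla\phi\cdot\nabla+\frac12\nabla^2\phi)$. The form of
$e^{-i\tau Q}\hh e^{i\tau Q}$ has the same domain and the same potential $k$, and its other coefficients are
smooth functions of $(hx,h\tau)$. Its $j$-th derivative in $\tau$ is therefore $O(h^j)$ relative to the form
norm, uniformly in $Z$.

Let $\tilde\hh$ be a real $C_0^\infty$ function of $\hh$ which equals $\hh$ on the range of $\Pi_1$. By the
Helffer-Sj\"ostrand formula, the $j$-fold commutator of $Q$ with $\tilde\hh$ has norm $O(h^j)$. Put
$\tilde u_s=e^{-is\tilde\hh}f$. Induction on $n$ gives
\begin{equation}\label{moments}
\|(Q-z)^n\tilde u_s\|\le C_n(\ell^{-1}+h\rho)^n\le C_n't^{-n/2},\qquad0\le s\le\rho .
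\end{equation}
Moreover $\|u_s-\tilde u_s\|=O(h^\infty)$, because $\|\hh^nf\|\le C_nE_*^n$.

Let $F$ decrease from $1$ to $0$, with $F'=-\zeta^2$ and $\zeta\in C_0^\infty(\R)$. Let $F_s$ and $\zeta_s$ be
these functions evaluated at $(\phi(x)-\phi(y)-zs/2)/\ell$. We choose $F$ so that $F_0f=0$. Then
\[
\frac d{ds}\langle u_s,F_su_s\rangle
=-\frac1\ell\big\langle\zeta_su_s,(Q-\Ab_h\cdot\nabla\phi-z/2)\zeta_su_s\big\rangle .
\]
Both $Qu_s$ and $Q\tilde u_s$ are bounded, so replacing $u_s$ by $\tilde u_s$ on the right costs
$O(h^\infty)$. The operator in the middle is at least $Q-2z/3\ge-C_n(Q-z)^{2n}$, and \eqref{moments} also
holds for $\zeta_s\tilde u_s$. Since $t=h^{-\eta}$, we conclude that $\langle u_s,F_su_s\rangle=O(h^\infty)$ for
$s\le\rho$. But $F_s=1$ on the support of $f$ when $s\ge C_1\ell$. This proves \eqref{claim}.
\end{proof}

\subsection{An a priori lower bound}

\begin{prop}\label{prop-apriori}
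If $b'$ is small enough, the following holds for admissible $\Phi$ and $\Delta=v\Phi$. For $\omega\le h^{b'}$,
up to errors $O(h^\eps)\|\Phi\|^2/\omega$,
\begin{equation}\label{ident}
\bb_\omega(P_\omega\Phi)=q_\omega(\Delta)+\cD'_\omega(vP_\omega\Phi)=\Re\Tr X+\cD_\omega(vP_\omega\Phi).
\end{equation}
Moreover,
\begin{multline}\label{apriori}
\cG(\Phi)\ge\mathcal U(\Phi)+c\ln t\,\big(\|\Phi^\perp\|^2+\|(1-P)\Phi\|^2\big)\\
+4T\sum_{\omega\le\omega_*}\big(\cD'_\omega(vP\Phi)+q_\omega(\Delta)-W_\omega(\Delta)\big)-O(h^\eps)\|\Phi\|^2 .
\end{multline}
\end{prop}

\begin{proof}
By Lemma~\ref{lem-av} we may replace $\Phi$ by $P_\omega\Phi$ in $q_\omega$ and $\Tr X$. A translation of the cubes
by at most $r_0$ changes $P_\omega$ by $O(\ell_1^{-1/2})$ in norm, so $P_\omega\Phi$ is symmetric up to a negligible
error. Now \eqref{ident} follows from \eqref{sumrule} and Lemma~\ref{lem-dos}.

For $\omega\le h^{b'}$ we insert \eqref{ident} and
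$\bb_\omega(\Phi)=\bb_\omega(P_\omega\Phi)+\bb_\omega((1-P_\omega)\Phi)$ in \eqref{split}. By \eqref{bulk},
$\omega\bb_\omega(\Psi)\ge c\|\Psi\|^2-C\|\Psi^\perp\|^2$. Therefore
\begin{multline*}
\mathcal K(\Phi)+4T\sum_{\omega\le h^{b'}}\bb_\omega((1-P_\omega)\Phi)\\
\ge c_1|\ln h|\,\|\Phi^\perp\|^2+c_1\sum_{\omega\le h^{2/3}}\frac T\omega\|(1-P_\omega)\Phi\|^2,
\end{multline*}
with $c_1$ independent of $b'$ and $\eta$. Let $\Phi^\flat$ be the restriction of $\Phi$ to $\delta(y)\le h^{-1/2}$.
Each $P_\omega$ in the last sum annihilates $\Phi^\flat$. So that sum is
$\gtrsim\ln t\,\|(1-P)\Phi\|^2+|\ln h|\,\|\Phi^\flat\|^2$.

For $\omega>h^{b'}$ we use $W_\omega\le q_\omega\le\|G\Delta\|_2^2$. We estimate the columns belonging to $\Phi^\flat$ by
\eqref{HS}, and the others by \eqref{free}. This gives
\[
4T\sum_{\omega>h^{b'}}(\bb_\omega-W_\omega)\ge-C(1+b'|\ln h|)\|\Phi^\flat\|^2-Ch^{1/4}\|\Phi\|^2,
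\]
with $C$ independent of $b'$. For small $b'$ the first term is absorbed. Dropping the non-negative terms with
$\omega_*<\omega\le h^{b'}$, we obtain \eqref{apriori}.
\end{proof}

\section{The Dirichlet form}\label{sec-dir}

In this section $\pi T\le\omega\le\omega_*$ and $\theta=t^{-1/10}$. A \emph{step function} is a function $\psi$ on
$\tO$ with $PI\psi=I\psi$.

\subsection{Reduction to rays}
On $\{(y,\xi_0):|\xi_0|=k(y)\}$ we use the Liouville measure $d\lambda$, which is $N_\pm\,dy$ times the uniform
probability in $\xi_0$. Let $x_s$ be the random ray which starts at $y$ with velocity $\xi_0$. At $\Sigma/h$ it is
refracted with probability $\mathcal T(\xi')$, taken to be zero for $|\xi'|\ge\min k_\pm$. Otherwise, and at the
outer wall, it is reflected.

We call $(y,\xi_0)$ \emph{good} if $\delta(y)\ge\ell_1$ and one of the following holds:
\begin{itemize}
\item $\delta(y)\ge4\rho\max k_\pm$;
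\item the length of the component of $\xi_0$ orthogonal to $\nabla\delta(y)$ differs by at least $\theta$ from each
of $0$, $k_+$ and $k_-$.
\end{itemize}
For $\delta(y)\ge\ell_1$, the fraction of directions which are not good is $O(\theta^{1/2})$. Since
$h\rho\ll\theta^9$, a good ray and its branches meet $\cS$ at most once for $|s|\le2\rho$, and they do so with normal
momenta $\gtrsim\theta^{1/2}$. Define
\[
\cC_\omega(\psi)=h^d\int_{\rm good}d\lambda\int_{\ell_1}^\rho2\omega e^{-2\omega s}\,
\mathbb E\Big[1_{\{\delta(x_s)\ge\ell_1\}}
\big|e^{-2i\int\Ab_h}\psi(hx_s)-\psi(hy)\big|^2\Big]ds,
\]
where $\Ab_h$ is integrated along the ray from $y$ to $x_s$. We also put
\[
e_1(u)=\sum_\pm\frac{N_\pm k_\pm^2}d\int_{\Omega_\pm}|\nabla_{2\Ab}u|^2,\qquad
e_2(u)=\int_\Sigma|u_+-u_-|^2 .
\]

\begin{lem}\label{lem-rays}
The following hold uniformly in $\omega$.
\begin{enumerate}
\item For step functions $\psi$,
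\[
\frac{2\omega}\pi h^{d-2}\min\big(\cD_\omega(\psi^h),16\,\cD'_\omega(\psi^h)\big)
\ge(1-o(1))\,\cC_\omega(\psi)-O(h^\eps)\|\psi\|^2 .
\]
\item Fix $u$ with $u_\pm\in C^\infty(\overline{\Omega_\pm})$. If $J=\infty$, assume that $u$ is smooth across
$\Sigma$. Then
\[
\frac{2\omega}\pi h^{d-2}\cD_\omega(u^h)\le\frac{e_1(u)}{2\nu^2}+\frac{\sigma\,e_2(u)}{2\pi\nu}
+o\Big(\frac1{t\nu}\Big).
\]
\end{enumerate}
\end{lem}

The proof is given in the appendix. The constants in (2) come from two computations. On free flights we use
$\int_0^\infty2\nu e^{-2\nu s}s^2ds=1/(2\nu^2)$. A refracted ray is described by its point $z\in\Sigma/h$, its
tangential momentum $\xi'$, and the times $s_1,s_2$ spent before and after $z$. In these coordinates
$d\lambda=(2\pi)^{-d}dz\,d\xi'\,ds_1$. Counting both directions of crossing, the weight per unit area of $\Sigma$ is
\begin{equation}\label{flux}
2h\int\mathcal T(\xi')\frac{d\xi'}{(2\pi)^d}\iint2\omega e^{-2\omega(s_1+s_2)}ds_1\,ds_2=\frac\sigma{2\pi\nu}.
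\end{equation}

\subsection{Compactness and lower semicontinuity}
The next lemma is in the spirit of \cite{BBM}. We cover each $\Omega_\pm$, with bounded overlap, by balls of radius
$1/(4\nu)$ centered in it, and take a subordinate partition of unity $\vartheta_i$ on $\Omega_\pm$ with
$|\nabla\vartheta_i|\lesssim\nu$. Let $O_i$ be the intersection of $\Omega_\pm$ with the concentric ball of radius
$1/\nu$. Put $M_\nu\psi=\sum_i\vartheta_i\psi_i$, where $\psi_i$ is the mean of $\psi$ on $O_i$. Then
\begin{equation}\label{Mnu}
\|M_\nu\|_{L^p\to L^r}\lesssim\nu^{d(1/p-1/r)},\qquad p\le r .
\end{equation}

\begin{lem}\label{lem-cl}
\begin{enumerate}
\item For all $\psi\in L^2(\tO)$,
\[
\|\psi-M_\nu\psi\|^2+\nu^{-2}\sum_\pm\|\nabla M_\nu\psi\|^2_{L^2(\Omega_\pm)}
\lesssim\cC_\omega(\psi)+\nu^{-2}\|\psi\|^2 .
\]
\item Let $\omega/T$ be fixed. Suppose that $\|\psi_h-\tilde\psi_h\|=O(1/t)$ and that
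$\tilde\psi_h\rightharpoonup u$ in $H^1(\Omega_+)\oplus H^1(\Omega_-)$. Then
\[
\cC_\omega(\psi_h)\ge\frac{e_1(u)-o(1)}{2\nu^2}+\frac{\sigma}{2\pi\nu}\big(e_2(u)-o(1)\big)_+ .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $O'$ be $O_i$ with the layer $\delta(\cdot/h)<\ell_1$ removed. The layer is a negligible fraction of $O_i$. A
good segment with both ends in $O'$ cannot meet $h\cS$, since it would cross it exactly once. So from each $x\in O'$,
all but a fraction $o(1)$ of the points $x'\in O'$ are reached by a free flight which is counted in $\cC_\omega$. Such
a pair has weight $\gtrsim\nu^d\,dx\,dx'$, and its magnetic phase is $O(1/\nu)$.

Any two points of $O'$ reach a common subset of measure at least $|O'|/2$. Averaging the triangle inequality over this
subset, we bound $\nu^d\iint_{O'\times O'}|\psi(x)-\psi(x')|^2$ by a constant times the same integral over the counted
pairs. Thus
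\[
\sum_i\int_{O_i}|\psi-\psi_i|^2\lesssim\cC_\omega(\psi)+\nu^{-2}\|\psi\|^2 .
\]
This implies (1), because neighboring sets $O_i$ overlap in measure $\gtrsim\nu^{-d}$.

(2) On compact subsets of $\Omega_\pm$, the functions
$\nu\big(e^{-2i\int\Ab}\psi_h(x+s\xi_0/\nu)-\psi_h(x)\big)$ of $(x,\xi_0,s)$ converge to
$s\,\xi_0\cdot\nabla_{2\Ab}u$ as distributions. By lower semicontinuity of the $L^2$ norm, the free flights give the
first term.

For the refracted rays, we restrict $\omega s_1$ and $\omega s_2$ to a compact subset of $(0,\infty)$, and $|\xi'|$ to a
compact subset of $(0,\min k_\pm)$. These rays are counted when $h$ is small. Since $\mathcal T/\sigma$ is bounded
uniformly in $Z$, they carry a fraction of \eqref{flux} as close to $1$ as we wish.

On this set, the values of $\psi_h$ at the two ends of the ray converge to the two traces of $u$ at $hz$, in $L^2$ of the
normalized weight. For $\tilde\psi_h$ this follows from the $H^1$ bound and the compactness of the trace map. The
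difference $\psi_h-\tilde\psi_h$ contributes $O(\nu\|\psi_h-\tilde\psi_h\|^2)=O(1/t)$ to the squared norm. The magnetic
phase tends to zero, and we get the second term.
\end{proof}

In (1), the values of $\psi$ in the removed layer must be controlled as well. We use (1), and claim it, only for functions
which vanish on that layer, such as step functions. The layer then contributes $O(h^\eps)\|\psi\|^2$.

\section{Proof of Theorems~\ref{thm-main} and \ref{thm-sharp}}\label{sec-proof}

We put $\widehat\cG=h^{d-2}t^2\cG$ and $\cN=h^{1-d}/t$. Summing over $\nu=\pi t,3\pi t,\dots$, we have
\begin{equation}\label{sums}
\pi t^3\sum_\nu\nu^{-3}=c_0,\qquad t^2\sum_\nu\nu^{-2}=\tfrac18 .
\end{equation}

\subsection{The lower bound}

\begin{prop}\label{prop-lb}
Let $\Phi_h\ne0$ be admissible, let $M_h^2=h^{d-2}\|\Phi_h\|^2$, and suppose that $\widehat\cG(\Phi_h)\le CM_h^2$. Then,
along a subsequence, $M_h\to M<\infty$, and there is $u\ne0$ in the domain of $\mathcal Q$ such that
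\[
h^{d-2}\|\Phi_h/M_h-Iu\|^2\to0,\qquad
\liminf M_h^{-2}\,\widehat\cG(\Phi_h)\ge\mathcal Q(u)+M^2\mathcal R(u).
\]
\end{prop}

\begin{proof}
We omit the index $h$ on $\Phi$. Define the step function $\psi$ by $M_hI\psi=P(\Phi-\Phi^\perp)$. By hypothesis, the sum
of the non-negative terms in \eqref{apriori} is $O(t^{-2})\|\Phi\|^2$. Hence
\begin{equation}\label{close}
h^{d-2}\|\Phi/M_h-I\psi\|^2\lesssim\frac1{t^2\ln t},
\end{equation}
and $\|\psi\|$ is of order one.

\emph{Step 1. $M_h$ is bounded.} Let $\omega=\pi T$. By \eqref{ident}, \eqref{close} and the bound on $\cD'_\omega$, we have
$q_\omega(\Delta)\gtrsim M_h^2\cN$. Apply \eqref{window} with $\omega'$ a large fixed multiple of $\omega$. By
\eqref{cluster}, the squares of the largest $C\cN t^2$ singular values of $S$ have sum $\gtrsim M_h^2\cN$. Jensen's
inequality in \eqref{weyl} then gives
\[
q_\omega-W_\omega\gtrsim\cN\min(M_h^4t^{-2},M_h^2).
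\]
By \eqref{apriori} the left side is $O(\cN M_h^2t^{-2})$. So $M_h$ is bounded.

\emph{Step 2. Compactness.} The forms $\cD_\omega$ and $\cD'_\omega$ are non-negative and at most
$\|G\Delta\|_2^2+\|\Delta G'\|_2^2$. So \eqref{close}, \eqref{HS} and \eqref{local} allow us to replace $vP\Phi$ by
$M_h\psi^h$ in them. This changes their square roots by at most $CM_h(h^{2-d}/(\omega t^2\ln t))^{1/2}$. With
Lemma~\ref{lem-rays} we get
\[
\sum_{\omega\le\omega_*}\frac T\omega\,\cC_\omega(\psi)\lesssim t^{-2}.
\]
By Lemma~\ref{lem-cl}, $\tilde\psi=M_{\pi t}\psi$ is bounded in $H^1(\Omega_+)\oplus H^1(\Omega_-)$, and
$\|\psi-\tilde\psi\|=O(1/t)$. Along a subsequence $\tilde\psi$ converges to some $u\neq0$, weakly in that space and strongly
in $L^4$. If $g_-=0$, then $u_-=0$.

There is also a frequency $\nu_1\in[t^{1.1},t^{1.2}]$ with $\cC_{h\nu_1}(\psi)\lesssim1/(t^2\ln t)$. Put
$\psi_0=M_{\nu_1}\psi$. We apply Lemma~\ref{lem-cl} at $\nu_1$, and we apply \eqref{Mnu} separately to $\tilde\psi\in L^6$
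and to $\psi-\tilde\psi\in L^2$. This gives
\[
\|\psi-\psi_0\|=o(1/t),\qquad\|\psi_0\|_\infty\lesssim\nu_1^{1/2}+\nu_1^{3/2}/t=o(t).
\]
It also gives $\psi_0\to u$ in $L^4$, because $\nu_1^{3/4}/t\to0$.

\emph{Step 3. The energy.} Let $\omega/T$ be fixed. We split $S=S_0+S_1$, where $S_0$ corresponds to $M_h\psi_0^h$. By Step 2,
\eqref{close}, \eqref{local} and Lemma~\ref{lem-quartic},
\[
\|S_0\|=o(1),\qquad\|S_0\|_4^4\lesssim M_h^4\cN t^{-2},\qquad\|S_1\|_2^2=o(M_h^2\cN t^{-2}).
\]
So \eqref{expand} and \eqref{ident} give
\[
\cD'_\omega(vP\Phi)+q_\omega-W_\omega\ge\cD_\omega(vP\Phi)+\tfrac12\Re\Tr X_0^2-o(M_h^2\cN t^{-2}).
\]
We replace $vP\Phi$ by $M_h\psi^h$ as in Step 2, and use Lemmas~\ref{lem-rays}, \ref{lem-cl} and \ref{lem-quartic}. Multiplied
by $4Th^{d-2}t^2M_h^{-2}$, the right side is at least
\[
\frac{\pi t^3}{\nu^3}\Big(e_1(u)+M^2\sum_\pm N_\pm\int_{\Omega_\pm}|u|^4\Big)
+\frac{t^2}{\nu^2}\,t\sigma\,\big(e_2(u)-o(1)\big)_+-o(1).
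\]
This quantity is bounded above, so $e_2(u)=0$ when $J=\infty$. We keep the first $n$ terms of the sum in \eqref{apriori}, and
evaluate $\mathcal U$ by \eqref{phi}. Letting $h\to0$ and then $n\to\infty$, we conclude by \eqref{sums}.
\end{proof}

\subsection{The upper bound}

\begin{prop}\label{prop-ub}
Let $u$ be as in Lemma~\ref{lem-rays}(2), with $u_-=0$ if $g_-=0$. There are admissible $\Phi_h$ such that, uniformly in
$M\in(0,1]$,
\[
M^{-2}\,\widehat\cG(M\Phi_h)\le\mathcal Q(u)+M^2\mathcal R(u)+o(1).
\]
\end{prop}

\begin{proof}
Let $u_h$ be $u$ times a smooth cut-off which vanishes within distance $t^{-6}$ of $h\cS$ and equals $1$ beyond $2t^{-6}$. Let
$\Phi=\Phi_h$ be the symmetrization of $Iu_h$. Then $\|u-u_h\|\lesssim t^{-3}$, while $\Phi-Iu_h$ and $(1-P)\Phi$ are negligible
relative to $\|\Phi\|$. So $\mathcal K$ is negligible in \eqref{split}, and $\mathcal U$ gives the terms with $U_\pm$.

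For all $\omega$, the operator $S$ belonging to $M\Phi$ satisfies $\|S\|\lesssim M/\nu$ and $\|S\|_2^2\lesssim M^2h^{1-d}/\nu$. By
Lemma~\ref{lem-det} we may replace $W_\omega$ by $\Re\Tr X-\frac12\Re\Tr X^2$. By \eqref{local}, Lemma~\ref{lem-quartic} and
dominated convergence, the terms $\Tr X^2$ contribute $M^4(\mathcal R(u)+o(1))$ to $\widehat\cG$.

The remaining terms are quadratic, so we take $M=1$. By \eqref{free} with $1/L=ht^6$,
\[
4T\sum_{\omega>\omega_*}|\bb_\omega(\Phi)-\Re\Tr X|\lesssim\frac{ht^6}{\omega_*}\|\Phi\|^2=t^{-3}\|\Phi\|^2 .
\]
For $\omega\le\omega_*$, \eqref{ident} shows that $\bb_\omega(\Phi)-\Re\Tr X$ equals $\cD_\omega(vP\Phi)$ up to a negligible multiple
of $h^{2-d}/\omega$. By \eqref{HS} and \eqref{local},
\[
\cD_\omega(vP\Phi)\le(1+t^{-1})\,\cD_\omega(u^h)+Ct^{-5}h^{2-d}/\omega .
\]
By Lemma~\ref{lem-rays}(2) and \eqref{sums}, these frequencies contribute at most $c_0e_1(u)+Je_2(u)+o(1)$ to $\widehat\cG$, the
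second term being absent if $J=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The functions allowed in Proposition~\ref{prop-ub} are dense in the domain of $\cE$. Hence
$\limsup\inf\widehat\cG\le\min\cE\le0$.

Let $\widehat\cG(\Phi_h)\le o(1)$. If $M_h\to0$, then $\liminf\widehat\cG(\Phi_h)\ge0=\cE(0)$ by \eqref{apriori}. Otherwise
Proposition~\ref{prop-lb} applies to a subsequence, and we put $\psi=Mu$. In both cases there is $\psi$ with
\[
h^{d-2}\|\Phi_h-I\psi\|^2\to0,\qquad\liminf\widehat\cG(\Phi_h)\ge\cE(\psi).
\]
Thus $\inf\widehat\cG\to\min\cE$, and almost minimizers converge along subsequences to minimizers of $\cE$. The theorem follows from
Lemma~\ref{lem-red}, applied with $\Phi_h=2gv\alpha_h$, and from \eqref{phi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sharp}]
Let $\mu>0$. If $\cG(\Phi_h)\le0$ with $\Phi_h\ne0$ along a sequence $h\to0$, then Proposition~\ref{prop-lb} gives $u\ne0$ with
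$\mathcal Q(u)\le0$, which is impossible. So for small $h$, Lemma~\ref{lem-red} shows that any state with
$\cF(\Gamma)\le\cF(\Gamma_{\rm n})$ has $gv\alpha=0$. Its energy is then that of the non-interacting gas, whose unique minimizer is
$\Gamma_{\rm n}$.

Let $\mu<0$. After scaling, there is $u$ as in Proposition~\ref{prop-ub} with $\cE(u)<0$. For small $h$ we then have
$\cG(M\Phi_h)<0$ for all $M\in(0,1]$. We let $M\to0$ and use the last assertion of Lemma~\ref{lem-red}.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem-rays}}

We use the leading term of geometric optics for one transversal encounter with the interface; see \cite{JSS} for the general theory of
ray splitting. Here $\omega\le\omega_*$, so the lengths $\ell$, $1/E_*$, $1/\omega$ and $\rho$ all lie between $h^{-1+3b}$ and $h^{-1}$.

\subsection*{The beams}
Let $(y,\xi_0)$ be within distance $\ell$, in $y$, of a good point, and let $|E|\le E_*$. Write $f=e^{i\xi_0\cdot x}\chi^E$ with
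$\chi^E=\chi_ye^{iE\xi_0\cdot x/k^2}$. If $|\nabla\phi|=k$, then
\[
(\hh-i\omega)(e^{i\phi}A)=e^{i\phi}\Big(-i\big(\nabla\phi\cdot\nabla_{\Ab_h}+\tfrac12\nabla^2\phi+\omega\big)A
-\tfrac12\nabla_{\Ab_h}^2A\Big).
\]
The incident beam has $\phi=\xi_0\cdot x$ and
\begin{equation}\label{beam}
A(x)=i\int_0^\infty e^{-\omega s}\exp\Big(i\int_{x-s\xi_0}^x\Ab_h\Big)\chi^E(x-s\xi_0)\,ds,
\end{equation}
so that the first order term equals $f$.

If the beam meets $\cS$, we add a reflected and a refracted beam. Their phases are the outgoing solutions of $|\nabla\phi|=k$ which equal
$\xi_0\cdot x$ on $\cS$. Their amplitudes solve the homogeneous transport equation, with boundary values $(\tau-1)A$ and $\tau A$
respectively, where
\[
\tau=\frac{2p}{p+p'+2iZ}.
\]
Here $p$ and $p'$ are the normal momenta on the incident side and on the other side, and $\tau=0$ at the outer wall. The new phases have
Hessians $O(h/\theta)$, so there is no caustic before time $2\rho$. If $p'$ is imaginary, we use instead of the refracted beam its
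boundary value times $e^{-|p'|\delta}$, cut off at $\delta\sim\ell$. We cut all beams off between times $\rho$ and $2\rho$, at a cost
$O(h^\infty)$.

The sum $u_{\rm app}$ lies in $H_0^1$, and the choice of $\tau$ makes it satisfy the jump condition up to derivatives of the amplitudes. The
amplitudes are $O(\ell^{1-d/2})$, and each derivative gains a factor $h^{1-4b}$, uniformly in $Z$. So $(\hh-i\omega)u_{\rm app}-f$ consists of a
volume term of norm $O(h^{9/10})$, together with a single layer on $\Sigma/h$ and an evanescent term, both with $L^2$ densities of norm
$O(h^{2/5})$. By the trace theorem,
\begin{equation}\label{WKB}
\|Gf-u_{\rm app}\|\lesssim h^{1/3}/\omega .
\end{equation}
The evanescent wave itself obeys the bound \eqref{WKB}, and we drop it. The same construction applies to $G'$, with $\Ab$ replaced by $-\Ab$,
and to $G^*$ and $G'^*$, along the backward ray.

A step function satisfies $\|\psi\|_\infty^2\le(h\ell_1)^{-d}\|\psi\|^2$, and $E_*\omega^{-1}h^{2/3}(h\ell_1)^{-d}$ is negligible. So \eqref{WKB}
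allows us to use the beams in \eqref{frame}, even after multiplication by $\psi^h$.

Label the rays of a beam by their starting points $y+z$, with $z\perp\xi_0$ and $|z|\le\ell$. Where $s\ge\ell_1$ and $\delta(x_s)\ge\ell_1$, the
forward branches meet neither each other nor the backward branches. Indeed, near $\cS$ they all advance tangentially with speed
$\gtrsim\theta$, and their widths are $O(\ell\theta^{-1})\ll\theta\ell_1$. The transport equation conserves flux up to the factor
$e^{-2\omega s}$, and at $\Sigma/h$ the flux splits in the proportions $|\tau|^2p'/p=\mathcal T$ and $1-\mathcal T$. Hence on this region
$|u_{\rm app}|^2dx$ is the image under $x_s$ of the measure
\begin{equation}\label{mass}
e^{-2\omega s}\,ds\;\Big|\int\chi_y(y+z+s'\xi_0)e^{iEs'}ds'\Big|^2k\,dz,
\end{equation}
weighted by the probability of the branch. Apart from a common factor, the beams for $G$ and $G'$ carry the phases $e^{i\int\Ab_h}$ and
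$e^{-i\int\Ab_h}$.

In \eqref{mass} we have omitted a factor $1+O(\omega\ell)$, independent of $E$, under the integral sign. The resulting error is negligible, by
Plancherel's theorem in $E$ and because each branch of the flow preserves $d\lambda$. By Plancherel's theorem again, the last factor of
\eqref{mass} has total mass $2\pi(1-O(h^\eps))$ on $\{|E|\le E_*,\ z\perp\xi_0\}$, and it does not depend on $y$. Finally, on $|E|\le E_*$ we have
$(2\pi)^{-d}dy\,d\xi=(1+O(h^\eps))\,d\lambda\,dE$.

\subsection*{The lower bounds}
We apply \eqref{frame} to $G\psi^h-\psi^hG'$. For a step function and $|z|\le\ell$,
\[
\|\psi(\cdot+hz)-\psi\|^2\lesssim(\ell/\ell_1)\|\psi\|^2 .
\]
So by \eqref{HS} we may replace $G\psi^h\chi_y$ by $h\psi(hy)G\chi_y$. We keep only the packets considered above, and only the region where
\eqref{mass} holds. There the integrand is
\[
h^2\big|\psi(hy)-e^{-2i\int\Ab_h}\psi(hx_s)\big|^2
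\]
times the measure \eqref{mass}. At a negligible cost we replace $\psi(hy)$ by $\psi(h(y+z))$, and we take $y+z$ as the new variable. Every good point
is covered, and we obtain the bound for $\cD_\omega$.

The function $r(E)=(E^2+\omega^2)^{-1/2}$ satisfies $\omega|r(E)^2-r(E')^2|\le2|r(E)-r(E')|$. Expanding in eigenfunctions, we deduce
\[
\cD'_\omega(\Delta)\ge\tfrac18\|(\Im G)\Delta-\Delta(\Im G')\|_2^2 .
\]
The backward beams vanish on the region we have kept, so $(\Im G)f$ may be replaced there by $Gf/2i$, and likewise for $G'$. The same computation now
gives the bound for $16\,\cD'_\omega$.

\subsection*{The upper bound}
We apply \eqref{frame} to $Gu^h-u^hG'$. The packets with $\delta(y)<\ell_1$ contribute negligibly by \eqref{HS}, and so do those with $|E|>E_*$ by
\eqref{packet}.

For the good packets we use the beams. Since $u$ is bounded, the parts of the beams where $s<\ell_1$ or $\delta(x_s)<\ell_1$ are negligible. By Taylor's
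formula and \eqref{flux}, the contributions to $\frac{2\omega}\pi h^{d-2}\cD_\omega(u^h)$ are at most:
\begin{itemize}
\item $e_1(u)/(2\nu^2)+O(\nu^{-3})$ from the free flights;
\item $O(\nu^{-3})$ from the reflected rays;
\item $\sigma e_2(u)/(2\pi\nu)+O(\sigma\nu^{-2})$ from the refracted rays, and only $O(\nu^{-3})$ if $u$ is smooth across $\Sigma$.
\end{itemize}
Since $\sigma=O(1/t)$ when $J<\infty$, all these errors are $o(1/(t\nu))$.

The remaining packets form a set of $h^d\lambda$-measure
\begin{equation}\label{badset}
O(h\rho\,\theta^{1/2})=O(t^{-3/100}/\nu).
\end{equation}
Write $u=u_1+1_\Omega u_2$ with $u_1,u_2$ smooth on $\R^d$, and let $1_+$ be the indicator of $\Omega/h$. Then
\[
Gu^h-u^hG'=(Gu_1^h-u_1^hG')+1_+(Gu_2^h-u_2^hG')+[G,1_+]u_2^h .
\]
Each of the first two terms contains $G(u_i^h\overline\hh-\hh u_i^h)G'$, where the middle factor is a first order operator with coefficients $O(h^2)$.
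Applied to $f$, these terms have norm $\lesssim h\nu^{-1}(\|G'f\|+1)$. By \eqref{packet} they contribute $O(\nu^{-2})$ times \eqref{badset}.

The last term is needed only if $J<\infty$, and then $Z^2\gtrsim t$. By Green's formula and \eqref{mor3},
\[
|\langle\hh w',1_+w\rangle-\langle w',1_+\hh w\rangle|\lesssim Z^{-1}\cA(w)^{1/2}\cA(w')^{1/2}.
\]
Take $w'=G^*f'$ with $\|f'\|=1$, so that $\cA(w')\lesssim1/\omega$. Split $w=Gf$ into $O(|\ln h|)$ spectral pieces, on which respectively $|\hh|\le\omega$,
$|\hh|\sim2^j\omega\le1$, and $|\hh|\gtrsim1$. By \eqref{cluster}, $\|\Pi_{\omega'}f\|^2\lesssim\omega'\ell$, so each piece has $\cA\lesssim\ell$. Using the
identity which led to \eqref{packet}, we get
\[
\omega\|[G,1_+]f\|^2\lesssim\frac{|\ln h|^2}{Z^2}\,\frac{\ell}{(1+\ell|E|)^2}.
\]
The same holds for the packet $u_2(h\cdot)f$. So this term contributes $O(|\ln h|^2/t)$ times \eqref{badset}, which is $o(1/(t\nu))$. This finishes the proof
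of Lemma~\ref{lem-rays}.\hfill$\Box$

\end{document}
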